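\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title[Smooth curves and strong foliations of Anosov diffeomorphisms]{Orbits of smooth curves and dynamical minimality of strong foliations of Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\ZZ{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\cW{\mathcal W}
\newcommand\cF{\mathcal F}
\newcommand\cU{\mathcal U}
\newcommand\cR{\mathcal R}
\newcommand\cC{\mathcal C}
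\newcommand\cS{\mathcal S}
\newcommand\cB{\mathcal B}
\newcommand\cV{\mathcal V}
\newcommand\dist{\operatorname{dist}}
\newcommand\ev{\operatorname{ev}}

\begin{document}

\begin{abstract}
Let $f$ be a $C^\infty$ diffeomorphism that is $C^1$ close to a hyperbolic automorphism $A$ of $\TT^d$. We prove that every compact $f$-invariant set containing a $C^2$ arc contains, up to the conjugacy with $A$, a coset of a nontrivial subtorus (Theorem~\ref{t=arc}). This extends a theorem of Franks from linear to nonlinear maps.

It follows that if the powers of $A$ are irreducible, then no strong stable or strong unstable foliation of $f$ has a proper invariant lamination (Theorem~\ref{t=foliation}). The center bundle may have any dimension, and no genericity, transversality or conformality is assumed.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $f$ be an Anosov diffeomorphism of $\TT^d$ whose unstable bundle has a dominated splitting $E^u=E^{uu}\oplus E^c$, and let $h$ be a conjugacy to its linear part: $h\circ f=A\circ h$. The unstable foliation of $f$ is minimal, because $h$ sends it to the unstable foliation of $A$. This argument says nothing about the foliation $\cW^{uu}$ tangent to $E^{uu}$, whose leaves are typically sent by $h$ to graphs of Weierstrass type.

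We use the terminology of Avila, Crovisier and Wilkinson~\cite{ACW}. A \emph{lamination} of an invariant foliation $\cF$ is a nonempty compact union of leaves, and $\cF$ is \emph{dynamically minimal} if its only $f$-invariant lamination is the whole manifold. Equivalently, the orbit of each leaf is dense. The first problem in~\cite{ACW} asks for a nonlinear counterpart to the orbit closure theorems of homogeneous dynamics. For invariant laminations on tori, its basic case is the following.

\begin{problem}\label{p=lam}
Suppose that no power of $A$ preserves a nontrivial proper subtorus. Must $\cW^{uu}$ be dynamically minimal?
\end{problem}

When $\dim E^c=1$, a leaf and its stable saturation separate the manifold locally, so that two leaves can cross in a robust way. From such crossings, the topological drift argument of~\cite{ACW} produces center arcs inside a lamination. Minimality for every such map of $\TT^3$ is announced there, as part of a joint work with Eskin, Potrie and Zhang; see also~\cite{CP} for open and dense statements with $1$-dimensional center.

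When $\dim E^c\geq 2$ there need not be any crossing, and the dynamics along the center is not conformal. Gogolev~\cite[\S4.2]{Go} asked whether the $1$-dimensional strong unstable foliation remains minimal under small perturbations of an irreducible automorphism. On the measure-theoretic side, the rigidity theorems of Katz~\cite{Katz} and of Brown, Eskin, Filip and Rodriguez Hertz~\cite{BEFR} require a quantitative form of non-integrability. Even in dimension $3$, the geometric criterion for it in~\cite{EPZ} is applied to measures already known to have full support, so that Problem~\ref{p=lam} comes first.
\medskip

Problem~\ref{p=lam} is a special case of an older question, which belongs to Hirsch's study of invariant subsets of hyperbolic systems~\cite{Hirsch}.

\begin{problem}\label{p=arc}
Which compact $f$-invariant sets contain a smooth arc?
\end{problem}

For $f=A$, Franks~\cite{Franks} proved that an invariant compact set containing a $C^2$ arc contains a coset of a nontrivial subtorus, and Ma\~n\'e~\cite{Mane} extended this to rectifiable arcs. The statement is false for continuous arcs, by constructions of Hancock~\cite{Hancock} and Przytycki~\cite{Prz}. Since $h$ is only H\"older continuous, the linear theorem does not transfer to $f$. For invariant \emph{submanifolds} of nonlinear systems, see~\cite{Zeghib}.

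Our main result is that the conclusion of Franks holds for all smooth perturbations.

\begin{maintheorem}\label{t=arc}
Let $A$ be a hyperbolic automorphism of $\TT^d$ and let $\alpha\in(0,1]$. There is a $C^1$ neighborhood $\cU$ of $A$ with the following property. If $f\in\cU$ is $C^\infty$ and $\Lambda$ is a compact $f$-invariant set containing a $C^{1+\alpha}$ arc, then $h(\Lambda)$ contains a coset of a nontrivial subtorus that is invariant under a power of $A$.
\end{maintheorem}

There is no assumption on the spectrum of $A$: complex eigenvalues, Jordan blocks and resonances are allowed. Call $A$ \emph{totally irreducible} if it satisfies the hypothesis of Problem~\ref{p=lam}. This holds, for example, when the characteristic polynomial is irreducible over $\mathbb Q$ and its roots have distinct moduli.

\begin{maintheorem}\label{t=foliation}
Suppose that $A$ is totally irreducible, and let $f\in\cU$ be $C^\infty$. Then every $C^{1+\alpha}$ arc has a dense orbit. In particular, for every strong stable or strong unstable foliation $\cF$ of $f$:
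\begin{enumerate}
\item $\cF$ is dynamically minimal, for $f$ and for each iterate $f^k$, $k\geq1$;
\item the leaf of every periodic point is dense.
\end{enumerate}
Moreover, every $uu$-Gibbs measure of $f$ has full support.
\end{maintheorem}

This solves Problem~\ref{p=lam} near the linear maps, in every dimension and for every center dimension. We stress two limitations. The map $f$ has to be smooth and $C^1$ close to $A$. Also, we obtain dynamical minimality: we do not prove that each individual leaf is dense, so Gogolev's question is answered here only for invariant laminations.
\medskip

As in~\cite{ACW}, the proof builds arithmetic progressions transverse to the leaves. The use of the divergence of nearby leaves goes back to Margulis and Ratner~\cite{Margulis,Ratner}. Our inert vectors are named after the inert subspaces of Eskin and Mirzakhani~\cite{EM}, and we pass to stationary limits of magnified pictures in the manner of Furstenberg~\cite{Fu}. Two arguments take the place of transversality and conformality. The first is a counting argument based on almost periods of the torus (Section~\ref{s=drift}). The second is a transfinite induction on families of vectors that are visible at a positive proportion of scales in \emph{every} frame (Section~\ref{s=proof}).

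\section{Normal forms and statement of the central result}\label{s=statement}

\subsection{Notations}
Let $0<\chi_1<\dots<\chi_\ell$ be the logarithms of the moduli of the expanding eigenvalues of $A$, and let $L_1,\dots,L_\ell\subset\RR^d$ be the corresponding invariant subspaces. Set $L^j=L_1\oplus\dots\oplus L_j$. For $x\in\TT^d$, the \emph{weak leaf} $\cW^j(x)=x+L^j$ is an injectively immersed affine space. Its Euclidean distance is written $|y-y'|$, while $d(y,y')$ is the distance in $\TT^d$.

The letters $c$ (small) and $C$ (large) denote positive constants that depend only on $A$ and may change from line to line. The constants implied by $\lesssim$ and $\asymp$ may also depend on $f$ and $\Lambda$. The letter $\eps$ denotes a positive exponent, also allowed to change from line to line, which can be made as small as we wish by shrinking $\cU$.

\subsection{Sub-resonant polynomials}
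Fix $j$. Let $\EE_i$ be a Euclidean copy of $L_i$ and let $\EE=\EE^j=\EE_1\oplus\dots\oplus\EE_j$. The coordinates of $\EE_i$ are given the \emph{weight} $\chi_i$, and the dilation $\delta^t$ multiplies $\EE_i$ by $e^{t\chi_i}$. Let $\cR$ be the space of polynomials on $\EE$ of weighted degree at most $\chi_j$.

Let $G$ be the group of invertible polynomial maps of $\EE$ whose $i$-th component has weighted degree at most $\chi_i$. Thus $g(v)_i$ is the sum of an invertible linear function of $v_i$ and a polynomial in $v_1,\dots,v_{i-1}$. The group $G$ acts linearly and faithfully on $\cR$, and we measure distances in $G$ by the operator norm. The \emph{size} $|g|$ is the larger of the norms of $g$ and $g^{-1}$.

Let $G_0\subset G$ be the centralizer of the dilations. Keeping only the terms of top weight gives a homomorphism $G\to G_0$, whose kernel we call $N$. Note that
\begin{equation}\label{e=central}
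g(v+u)=g(v)+u\qquad\text{for } g\in N,\ v\in\EE,\ u\in\EE_j.
\end{equation}

We will consider maps $F$ whose arguments and values are points of $\TT^d$, vectors and elements of $G$. Such a map is \emph{tame} if, on arguments of size at most $R\geq1$, its values have size $\lesssim R^C$ and
\[d(F(p),F(p'))\lesssim R^C d(p,p')^c.\]
Compositions of tame maps are tame.

\subsection{Charts on weak leaves}
The smooth structure of $f$, transported by $h$, gives the weak leaves of $A$ a second, polynomial structure. The next two propositions are proved in Section~\ref{s=prelim}.

\begin{proposition}\label{p=charts}
A $C^\infty$ diffeomorphism $f\in\cU$ determines homeomorphisms $\exp_x=\exp^j_x\colon\EE^j\to\cW^j(x)$, for $x\in\TT^d$ and $1\leq j\leq\ell$, such that $\exp_x(0)=x$ and:
\begin{enumerate}
\item $A^k\circ\exp_x=\exp_{A^kx}\circ\,\delta^k\circ D^k_x$ for $k\in\ZZ$, where $D_x^k\in G_0$ and $|D_x^k|\lesssim e^{\eps|k|}$;
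\item $\exp_y^{-1}\circ\exp_x\in G$ for $y\in\cW^j(x)$;
\item the maps $(x,v)\mapsto\exp_x(v)-x\in L^j$ and $(x,a)\mapsto\exp_x^{-1}(x+a)$ are tame;
\item for $i<j$, the map $(\exp^i_x)^{-1}$ consists of the first $i$ components of $(\exp^j_x)^{-1}$, restricted to $\cW^i(x)$.
\end{enumerate}
\end{proposition}

A \emph{$j$-plane} is a set $\exp_x^j(V)$, where $V\neq0$ is a linear subspace of $\EE_j$. It is a \emph{$j$-line} if $\dim V=1$. We reserve the word \emph{straight} for the affine structure of $\TT^d$. Iterating forward and passing to a limit, one sees that a compact $A$-invariant set containing an open piece of a $j$-plane contains a whole $j$-plane of the same dimension. In the same way, if it contains a straight segment parallel to $L^\ell$, then it contains a straight line.

\begin{proposition}\label{p=arcline}
If $\Lambda$ is a compact $f$-invariant set containing a $C^{1+\alpha}$ arc that is not everywhere tangent to $E^s$, then $h(\Lambda)$ contains a $j$-line for some $j$.
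\end{proposition}

\subsection{The central result}
Most of the paper is devoted to the following statement.

\begin{maintheorem}\label{t=line}
Let $f\in\cU$ be $C^\infty$. A compact $A$-invariant set that contains a $j$-line contains a straight line.
\end{maintheorem}

\begin{proof}[Proof of Theorem~\ref{t=arc}]
Replacing $f$ by $f^{-1}$ if the arc is tangent to $E^s$, we may apply Proposition~\ref{p=arcline} and Theorem~\ref{t=line}. The closure of a straight line is a coset of a nontrivial subtorus. Among the subtori having a coset in $h(\Lambda)$, let $T$ have maximal dimension. Suppose that the subtori $A^kT$ are pairwise distinct. A subsequence converges to a subtorus $T'$ having a coset in $h(\Lambda)$. Since $\TT^d/T'$ has no small subgroups, $T'$ contains all but finitely many terms of the subsequence. Hence $\dim T'>\dim T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t=foliation}]
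By Theorem~\ref{t=arc}, a compact invariant set containing a $C^{1+\alpha}$ arc is $\TT^d$. If $\Lambda$ is only $f^k$-invariant and contains such an arc, then $\Lambda\cup\dots\cup f^{k-1}(\Lambda)=\TT^d$. So $\Lambda$ has nonempty interior, and $\Lambda=\TT^d$ because $f^k$ is transitive. Strong leaves are $C^\infty$, which gives (1) and (2). The support of a $uu$-Gibbs measure is an invariant lamination~\cite{PS}, which gives the last claim.
\end{proof}

\section{Preliminaries on normal forms}\label{s=prelim}

In this section we work in the smooth coordinates of $f$. There is a dominated splitting $E^u=E_1\oplus\dots\oplus E_\ell$, with $E_i$ close to $L_i$. We identify $E_i(x)$ with $\EE_i$ by linear projection. Vectors of $E_i$ grow at rate $\chi_i$, up to $\eps$. The bundles $E_i$ and the maps $h^{\pm1}$ are H\"older continuous, with an exponent that depends only on $A$.

We use the normal forms of Guysinsky and Katok~\cite{GK}, with the complement by Kalinin and Sadovskaya~\cite{KS} on changes of base point. Their narrow band hypothesis holds when $\cU$ is small. In our notation, with $j=\ell$, they prove the following.

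\begin{theorem*}
There are $C^\infty$ diffeomorphisms $H_x\colon\cW^u(x)\to\EE^\ell$, depending continuously on $x$ in the $C^\infty$ topology, with $H_x(x)=0$ and $D_xH_x=\mathrm{Id}$, such that $H_{f(x)}\circ f\circ H_x^{-1}\in G$, and $H_y\circ H_x^{-1}\in G$ for $y\in\cW^u(x)$.
\end{theorem*}

\begin{proof}[Proof of Proposition~\ref{p=charts}]
\noindent{\bf Step 1:} \emph{graded coordinates.}
Let $\cR(x)=\{P\circ H_x:P\in\cR\}$. This space of functions depends only on the leaf $\cW^u(x)$, and composition with $f$ is a linear cocycle on the bundle $x\mapsto\cR(x)$. Order the monomials by weight and then by degree. The cocycle is then block triangular, and its diagonal blocks are products of symmetric powers of the maps $Df|_{E_i}$. Hence there is a continuous invariant splitting $\cR(x)=\bigoplus_a\cR_a(x)$, indexed by the weights, such that $\cR_a$ grows at rate $a$, up to $\eps$, in both time directions.

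Comparing growth rates shows that $\cR_a\cR_b\subset\cR_{a+b}$ when $a+b\leq\chi_\ell$, that the elements of $\cR_a(x)$ vanish at $x$ when $a>0$, and that $P\mapsto d_xP$ maps $\cR_{\chi_i}(x)$ onto $E_i(x)^*$. Choose $P_{i,x}\colon\cW^u(x)\to\EE_i$, with coordinates in $\cR_{\chi_i}(x)$, whose derivative at $x$ is the projection to $\EE_i$. Put $\Phi^j_x=(P_{1,x},\dots,P_{j,x})$. Then $\Phi^\ell_x$ differs from $H_x$ by an element of $G$, and the monomials of weight $a$ in $\Phi_x^\ell$ span $\cR_a(x)$. So the charts $\Phi_x^\ell$ satisfy (1) and (2).
\medskip

\noindent{\bf Step 2:} \emph{H\"older dependence on $x$.}
Fix an integer $r$ with $r\chi_1\geq2\chi_\ell+4$. The local unstable manifolds are uniformly $C^\infty$ graphs over $L^\ell$. They depend H\"older continuously on $x$ in the $C^0$ norm, hence by interpolation in the $C^{r+1}$ norm. So $f$ induces a H\"older cocycle on $r$-jets of functions along unstable leaves. This cocycle is also block triangular, and it has a dominated splitting indexed by weights. The splitting is H\"older, with an exponent that depends only on the growth rates and so only on $A$. By a dimension count, the bundle of weight $a\leq\chi_\ell$ consists of the jets of $\cR_a$. We may therefore choose the $P_{i,x}$ with H\"older $r$-jets.

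Let $P=P_{i,x}$ and $k\geq0$. On $\cW^u_{loc}(f^{-k}x)$ the function $P\circ f^k$ has $C^{r+1}$ norm $\lesssim e^{(\chi_\ell+1)k}$, while $f^{-k}\cW^u_{loc}(x)$ has diameter $\lesssim e^{-\chi_1k/2}$. If $T$ is the Taylor polynomial of order $r$ of $P\circ f^k$, it follows that $|P-T\circ f^{-k}|\lesssim e^{-k}$ on $\cW^u_{loc}(x)$. When $x$ moves by $\eta$, the function $T\circ f^{-k}$ changes by $\lesssim e^{Ck}\eta^c$. Taking for $k$ a small multiple of $|\log\eta|$, we see that $P_{i,x}$ is H\"older in $x$ for the $C^0$ norm.
\medskip

\noindent{\bf Step 3:} \emph{weak leaves.}
The level sets of $\Phi_x^j$ are the leaves of the strong foliation tangent to $E_{j+1}\oplus\dots\oplus E_\ell$. In $\RR^d$ these leaves are Lipschitz graphs, so two distinct points of one leaf separate at rate at least $\chi_{j+1}-\eps$. Two points of $h^{-1}\cW^j(hx)$ separate at rate at most $\chi_j+\eps$, since $h$ is at bounded distance from the identity. Hence $\Phi_x^j\circ h^{-1}$ is injective on $\cW^j(hx)$. By invariance of domain and compactness, the image of the unit ball contains a ball of uniform radius, and by equivariance the map is onto $\EE^j$. We let $\exp^j_{hx}$ be its inverse. Items (1), (2) and (4) follow from Step 1.

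By Step 2, $\exp_x^{-1}(x+a)$ is H\"older on bounded sets. Given $y\neq y'$ in a bounded part of $\cW^j(x)$, choose $k$ with $|A^ky-A^ky'|\asymp1$. Items (1) and (2) give $|\exp_x^{-1}y-\exp_x^{-1}y'|\gtrsim|y-y'|^C$. So $\exp_x(v)$ is also H\"older in $(x,v)$ on bounded sets. Rescaling by (1) gives (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p=arcline}]
Let $j$ be the largest index such that the tangent vector to the arc has somewhere a nonzero component in $E_j$. Shrink the arc so that this component never vanishes. For large $n$ let $I_n$ be a subarc such that $f^n(I_n)$ has length $1$. Then $f^k(I_n)$ has length $\lesssim e^{-c(n-k)}$ for $0\leq k\leq n$.

Let $o_k$ be the angular diameter of the set of $E_j$-components of the oriented tangent vectors to $f^k(I_n)$. For a suitable Euclidean norm, $Df|_{E_j}$ is conformal up to a factor $e^\eps$. Hence
\[o_0\lesssim e^{-c\alpha n},\qquad o_{k+1}-e^\eps o_k\lesssim e^{-c(n-k)}.\]
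If $\eps$ is small compared with $\alpha$, this gives $o_k\lesssim e^{-c\alpha(n-k)}$.

A subsequence of $f^n(I_n)$ converges to a Lipschitz curve $\sigma\subset\Lambda$ tangent to $E_j$. For each $m\geq0$, the tangent vectors to $f^{-m}\sigma$ lie in a cone of angle $\lesssim e^{-c\alpha m}$, and the same bound on the approximating arcs shows that $\sigma$ is not constant. Fix $x\in\sigma$. The length of $f^n\sigma$ grows at rate at most $\chi_j+\eps$, so $h(\sigma)\subset\cW^j(hx)$. Also $\Phi_x^{j-1}$ vanishes on $\sigma$. On the zero set of $\Phi^{j-1}$, the map $f^m$ acts linearly in the coordinate $P_j$, with distortion $\lesssim e^{\eps m}$. Letting $m\to\infty$, we find that $P_{j,x}(\sigma)$ is a segment. So $h(\sigma)$ is a piece of a $j$-line.
\end{proof}

\section{A sketch of the proof of Theorem~\ref{t=line} in a simplified setting}\label{s=sketch}

This section is a guide, and nothing later depends on it. Suppose that $A$ has three expanding eigenvalues, that $\Lambda$ is a union of $3$-lines, and that in normal forms the dynamics and the holonomies act on the center $\EE_1\oplus\EE_2$ by diagonal matrices. Assuming that $\Lambda$ contains no straight line, we look for an infinite arithmetic progression in a center leaf. Its backward iterates accumulate on a $1$-line or a $2$-line. One then starts again with this weaker line, and $1$-lines are straight.

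\smallskip\noindent\emph{Drift.}
A long piece of leaf returns close to itself. If the two strands stayed close for much longer than the return time, the leaf would be nearly periodic, and after rescaling it would be nearly straight. So the strands drift apart in polynomial time. From this we deduce that some point of the leaf has, at a positive proportion of scales, another strand of the same leaf at a center displacement $v$, with the same holonomy.

\smallskip\noindent\emph{Sums.}
Suppose that the leaf is accompanied in $\Lambda$ by a configuration $X$ of other leaves. Both strands carry a copy of $X$, so in the limit $\Lambda$ contains $X\cup(X+v)$. Repeating this gives sets of vectors $Z^1,Z^2,\dots$ such that all the sums $v^1+\dots+v^r$, with $v^i\in Z^i$, are displacements in $\Lambda$. If many of the $Z^i$ have a vector at one scale, we obtain a long progression.

\smallskip\noindent\emph{Non-conformality.}
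Each repetition moves the base point far along its leaf. This distorts the older sets $Z^i$ by an unbounded diagonal matrix that we cannot choose. We arrange that each $Z^i$ occupies a proportion $\beta_i>0$ of the scales whatever that matrix is. We have no lower bound on $\beta_i$, and $\sum\beta_i$ might converge. However, the construction can be continued through all countable ordinals, and then infinitely many $\beta_i$ exceed a common positive number.

\section{Properties of charts and inert vectors}\label{s=charts}

From now on $\Lambda$ is a compact $A$-invariant set that contains a $j$-line for some $j$ but \emph{no straight line}. We will reach a contradiction. Take $j$ minimal, and let $p$ be the largest dimension of a $j$-plane in $\Lambda$. Fix a $p$-dimensional subspace $V\subset\EE_j$, and let $H=\{D\in G_0:DV=V\}$. We have $V\neq\EE$, since $\Lambda$ contains no weak leaf.

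\subsection{Charts}
A \emph{chart} is a map $\psi=\exp_x\circ D$ with $D\in G_0$. Its \emph{center} is $x$ and its \emph{size} is $|\psi|=|D|$. The distance between charts is the distance between the pairs $(x,D)$. A chart is \emph{normalized} if $D$ is an orthogonal map of $\EE_j$, extended by the identity. Normalized charts form a compact set.

If $\psi$ is a chart, so are $A^k\psi$ and $\psi D$, for $D\in G_0$. There are $D_k\in H$ such that $A^k\psi D_k$ is normalized; we call $(D_k)_{k\in\ZZ}$ a \emph{normalizing sequence} for $\psi$. By Proposition~\ref{p=charts}(1),
\begin{equation}\label{e=normalize}
|\delta^kD_k|\lesssim|\psi|\,e^{\eps|k|},\qquad|\delta^{k'-k}D_k^{-1}D_{k'}|\lesssim e^{\eps|k'-k|}.
\end{equation}

Two charts of the same weak leaf are \emph{parallel} if they differ by an element of $N$. For $v\in\EE$, let $\psi*v$ be the unique chart parallel to $\psi$ with center $\psi(v)$, and let
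\[g_v^\psi=(\psi*v)^{-1}\circ\psi\in N.\]
These are tame functions of $(\psi,v)$, since the coefficients of a polynomial are determined by finitely many of its values. From the definitions and~\eqref{e=central},
\[A(\psi*v)=(A\psi)*v,\qquad(\psi D)*v=(\psi*Dv)D,\qquad(\psi*v)*u=\psi*(v+u)\]
for $D\in G_0$ and $u\in\EE_j$.

If the centers of two parallel charts $\psi,\psi'$ are within distance $T\geq1$, then $C\log T$ backward iterates bring them within bounded distance. Since dilations commute with $G_0$, this gives
\begin{equation}\label{e=size}
|\psi'|\lesssim|\psi|\,T^\eps.
\end{equation}

Let $\cC$ be the set of charts with $\psi(V)\subset\Lambda$. It is nonempty and closed, and it is preserved by the \emph{moves}
\[\psi\mapsto A^{\pm1}\psi,\qquad\psi\mapsto\psi D\quad(D\in H),\qquad\psi\mapsto\psi*u\quad(u\in V).\]

\subsection{Two estimates along a plane}
Let $\cS(\psi)$ be the space of functions on $V$ spanned by the matrix coefficients of $u\mapsto g_u^\psi$, acting on $\cR$. It contains the coordinates of $u\mapsto g_u^\psi(v)$, for every $v\in\EE$. A move changes $\cS(\psi)$ only by an affine change of the variable $u$, and $\dim\cS(\psi)$ is lower semicontinuous. Therefore the set
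\[\cC_0=\{\psi\in\cC:\dim\cS(\psi)\text{ is minimal}\}\]
is nonempty, closed and preserved by the moves. On $\cC_0$ the functions of $\cS(\psi)$, though only H\"older, satisfy an inequality of Bernstein type.

\begin{lemma}\label{l=bernstein}
Let $\psi\in\cC_0$, $P\in\cS(\psi)$ and $T\geq1$. For $u,u'\in V$ of norm at most $3T$,
\[|P(u)-P(u')|\lesssim|\psi|^C\,T^\eps\Big(\frac{|u-u'|}{T}\Big)^c\sup_{|s|\leq T}|P(s)|.\]
\end{lemma}

\begin{proof}
Suppose first that $\psi$ is normalized. Choose matrix coefficients forming a basis of $\cS(\psi)$, and as many points of $V$ at which their values form an invertible matrix. Since the dimension is constant on $\cC_0$, the same choice works for nearby charts of $\cC_0$. By compactness there is $T_0$ such that, for every normalized $\psi\in\cC_0$, each $P\in\cS(\psi)$ is a combination of matrix coefficients with scalars $\lesssim\sup_{|s|\leq T_0}|P(s)|$. Tameness then gives, for all $u,u'\in V$,
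\[|P(u)-P(u')|\lesssim(1+|u|+|u'|)^C|u-u'|^c\sup_{|s|\leq T_0}|P(s)|.\]

For general $\psi$, we have $P\circ D_k\in\cS(A^k\psi D_k)$. By~\eqref{e=normalize} we can choose $k$ such that $D_k|_V$ maps the ball of radius $T_0$ into the ball of radius $T$, while its inverse has norm $\lesssim|\psi|^CT^{\eps-1}$. Apply the last inequality to $P\circ D_k$.
\end{proof}

\begin{lemma}\label{l=sublinear}
If $|\psi|,|v|\leq M$ and $u\in V$ has norm at most $T$, where $T\geq1$, then $|g^\psi_u(v)+u|\lesssim M^CT^{1-c}$.
\end{lemma}

\begin{proof}
Choose $k$ with $e^{\chi_jk}\asymp T$. Passing to the normalized chart $A^{-k}\psi D_{-k}$, we can write $g_u^\psi=\delta^kg\,\delta^{-k}$ with $|g|\lesssim M^CT^\eps$. So $|g_u^\psi(v)-g_u^\psi(0)|\lesssim M^CT^\eps e^{(\chi_j-\chi_1)k}$. Finally $g_u^\psi(0)=-u$.
\end{proof}

\subsection{Inert vectors and progressions}

\begin{definition}
A vector $v\in\EE$ is \emph{inert} for $\psi$ if $g_u^\psi(v)\in v+V$ for all $u\in V$. A finite sequence $(v_1,\dots,v_r)$ is \emph{admissible} for $\psi$ if $\psi\in\cC$ and, when $r\geq1$, the vector $v_1$ is inert for $\psi$ and $(v_2,\dots,v_r)$ is admissible for $\psi*v_1$.
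\end{definition}

Thus $v$ is inert when the plane $(\psi*u)(v+V)$ does not depend on $u\in V$.

\begin{lemma}\label{l=admissible}
Admissibility is a closed condition on $(\psi,v_1,\dots,v_r)$, and it depends only on the classes of the $v_i$ in $\EE/V$. It is preserved when $\psi$ is replaced by $A^{\pm1}\psi$ or by $\psi*u$ with $u\in V$. It is also preserved when $\psi$ and the $v_i$ are replaced by $\psi D$ and $D^{-1}v_i$, with $D\in H$.
\end{lemma}

\begin{proof}
If $v_1$ is inert for $\psi$, then it is inert for $\psi*u$, and $\psi*u*v_1=\psi*v_1*u'$ for some $u'\in V$. Invariance under $\psi\mapsto\psi*u$ follows by induction on $r$. Since $\psi*(v_1+u)=\psi*v_1*u$, it implies that only the classes modulo $V$ matter. The other claims are immediate.
\end{proof}

The next lemma is the only place where the choice of $j$ and $p$ is used.

\begin{lemma}\label{l=progression}
There is no chart $\psi$ and vector $v\notin V$ such that the constant sequences $(v,\dots,v)$ of all lengths are admissible for $\psi$.
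\end{lemma}

\begin{proof}
Suppose otherwise. Let $\psi_0=\psi$ and $\psi_{s+1}=\psi_s*v$, and let $x_s$ be the center of $\psi_s$. Let $i$ be the least index with $v_i\neq0$. The charts $\psi_s$ are parallel, so the triangular form of the elements of $N$ gives
\[\psi^{-1}(x_s)=(0,\dots,0,sv_i,*,\dots,*).\]
Let $\bar\psi$ be a limit of the normalized charts $A^{-k}\psi D_{-k}$ as $k\to+\infty$.

If $i=j$, then $\psi(sv+V)\subset\Lambda$ for all integers $s\geq0$. The vectors $D_{-k}^{-1}v$ lie in $\EE_j\setminus V$ and tend to $0$. Hence $\bar\psi(\RR_+w+V)\subset\Lambda$ for some $w\in\EE_j\setminus V$. This contradicts the maximality of $p$.

If $i<j$, consider the chain $A^{-k}x_0,A^{-k}x_1,\dots$, stopped when it first leaves the unit ball around $A^{-k}x_0$. In the normalized chart, its $i$-th component moves by equal steps of length $\gtrsim e^{-(\chi_i+\eps)k}$. So it has $\lesssim e^{(\chi_i+\eps)k}$ steps. By~\eqref{e=size}, these steps satisfy $|x_{s+1}-x_s|\lesssim e^{\eps k}$. Hence the steps of the chain tend to $0$, and its total displacement along $L_{i+1}\oplus\dots\oplus L_j$ is $\lesssim e^{(\chi_i-\chi_{i+1}+\eps)k}$, which also tends to $0$. In the limit we get a nontrivial continuum in $\Lambda\cap\cW^i(\bar\psi(0))$, on which the first $i$ components of $\bar\psi^{-1}$ lie in a ray of $\EE_i$. By Proposition~\ref{p=charts}(4), it is a piece of an $i$-line. This contradicts the minimality of $j$.
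\end{proof}

\section{Drift: preparation for the proof of Theorem~\ref{t=line}}\label{s=drift}

Fix a normalized chart $\psi\in\cC_0$. Write $U=\psi(V)$ and $\psi_u=\psi*u$ for $u\in V$. The aim of this section is to find a point of $U$ that is accompanied, at a positive proportion of scales, by another strand of $U$ with an inert displacement and a parallel chart.

\begin{proposition}\label{p=companions}
There are a compact set $B\subset\EE\setminus V$ and an integer $C_1\geq1$ such that, for all large $n$, one can find $u_0\in V$ with $|\psi_{u_0}|\leq e^n$, and a set $K\subset\{0,\dots,C_1n-1\}$ with $\#K\gtrsim n$, having the following property. Let $(D_k)$ be a normalizing sequence for $\psi_{u_0}$, and let $\bar\psi_k=A^k\psi_{u_0}D_k$. For each $k\in K$ there are $u\in V$ and $v\in B$ such that:
\begin{enumerate}
\item $d(A^k\psi_{u}D_k,\ \bar\psi_k*v)\leq1/n$;
\item $\dist(g_s^{\bar\psi_k}(v)-v,V)\leq1/n$ for all $s\in V$ with $|s|\leq n$.
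\end{enumerate}
\end{proposition}

\subsection{Choice of scales}
The proof uses a large constant $Q$, depending only on $A$. The constants $c$ and $C$ do not depend on $Q$. We choose $Q$ after them, then $\eps$, and finally $n$. All the points $u\in V$ that occur have norm at most $e^{Q'n}$, where $Q'$ depends only on $A$ and $Q$. By~\eqref{e=size}, the corresponding charts satisfy $|\psi_u|\leq e^{\eps n}$.

An error is \emph{negligible} if it is at most $e^{-cQn}$, and $\approx$ denotes equality up to a negligible error. A ball is \emph{long} if its radius is at least $e^{cQn}$. By tameness, a negligible change in a chart has a negligible effect on some long ball, at the price of reducing $c$. It remains negligible after multiplication by $e^{Cn}$.

We say that $v$ is \emph{almost inert} for a chart $\varphi$ if $\dist(g_s^\varphi(v)-v,V)$ is negligible for all $s$ in a long ball of $V$ centered at $0$.

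\subsection{Slow divergence of two strands}

\begin{lemma}\label{l=drift}
There is $b\in(0,1)$, depending only on $A$, with the following property. Let $\cB\subset V$ be a ball of radius $R\geq e^{Qn}$ and let $r\in[0,e^{-n}]$. There is a ball $\cB_r\subset\cB$ of radius $R^b$ such that for each $u\in\cB_r$ one can find $u'\in V$, $v\in\EE$ and $D\in H$ with
\[\psi_{u'}\approx(\psi_u*v)D,\qquad|v|\approx\dist(v,V)\approx r,\qquad|D|\leq e^{\eps n},\]
and with $v$ almost inert for $\psi_u$.
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} \emph{an almost period.}
Let $c_1>0$ be small. Within distance $R^{c_1}$ of the center of $\cB$ there are $R^{c_1/2}$ points that are $R^{c_1/2}$-separated. By the pigeonhole principle, two of them satisfy $d(\psi_{u_1},\psi_{u_2})\leq R^{-c}$. Let $a=\psi(u_2)-\psi(u_1)\in L^j$. Then $a$ is within $R^{-c}$ of $\ZZ^d$, and $R^c\leq|a|\leq R^{Cc_1}$ by tameness. Working in the weak leaf of $U$, define the continuous function
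\[\theta(u)=\min\{|v|:\psi_u(v)+a\in U\},\qquad u\in V.\]
Note that $\theta(u_1)=0$.
\medskip

\noindent{\bf Step 2:} \emph{if $n$ is large, then $\theta>1$ somewhere in $B(u_1,R/2)$.}
Suppose not. Starting from $y_0=\psi(u_1)$, we find successively points $y_1,\dots,y_n\in U$ with $|y_{i+1}-y_i-a|\leq e^{\eps n}$. Indeed their parameters stay within $(n|a|e^{\eps n})^C$ of $u_1$, and this is less than $R/2$ if $c_1$ is small. Choose $k$ with $|nA^{-k}a|\asymp1$, so that $k\geq c\log R$. The points $A^{-k}y_0+iA^{-k}a$, for $0\leq i\leq n$, are then within $ne^{\eps n}R^{-c}$ of $\Lambda$. If this happened for arbitrarily large $n$, then $\Lambda$ would contain a straight segment parallel to $L^j$, hence a straight line.
\medskip

\noindent{\bf Step 3:} \emph{a local model for $\theta$.}
Let $u\in\cB$ satisfy $\theta(u)\leq1$, and choose $v,u'$ with $|v|=\theta(u)$ and $\psi_u(v)+a=\psi(u')$. Write $\psi_{u'}=\exp_{x'}\circ D'$ and put $\varphi=\exp_{x'-a}\circ D'$. This chart is $R^{-c}$-close to $\psi_{u'}$ and is centered at $\psi_u(v)$. Hence
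\[\varphi=(\psi_u*v)D,\qquad\text{with }D\in G_0,\ |D|\leq e^{\eps n}.\]
Let $\pi'$ be the orthogonal projection of $\EE$ with kernel $V'=DV$, and let
\[P_u(s)=\pi'g_s^{\psi_u}(v),\qquad s\in V.\]
The coordinates of $P_u$ belong to $\cS(\psi_u)$, and $|P_u(s)|$ is the distance from $0$ to the plane $\varphi(V)=\psi_u(v+V')$, measured in the chart $\psi_{u+s}$.

By tameness, $|\varphi(s')-(\psi_{u'}(s')-a)|\leq R^{-c}$ for $|s'|\leq R^c$. Let $T=R^{2b}$. For $|s|\leq3T$, the points of $\varphi(V)$ and of $U-a=\psi_{u'}(V)-a$ that lie in $\psi_{u+s}(B(0,3))$ have parameters $|s'|\leq T^C$. So if $b$ is small enough,
\begin{equation}\label{e=model}
\big|\min(\theta(u+s),2)-\min(|P_u(s)|,2)\big|\leq1/T\qquad\text{for }|s|\leq3T.
\end{equation}
For $b$ small we also have $\theta\leq1/2$ on $B(u_1,3T)$, because $\psi_{u_1}$ and $\psi_{u_2}$ are $R^{-c}$-close.
\medskip

\noindent{\bf Step 4:} \emph{the first exit.}
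Let $u^*$ be a point closest to $u_1$ at which $\theta=1$, and let $\rho=|u^*-u_1|$. Thus $3T\leq\rho\leq R/2$. Let $\bar u$ be the point of the segment $[u_1,u^*]$ at distance $3T$ from $u^*$. Lemma~\ref{l=bernstein} for $P_{\bar u}$, together with~\eqref{e=model}, gives
\[1\leq e^{\eps n}\Big(\sup_{B(\bar u,T)}\theta+1/T\Big).\]
So the supremum exceeds $e^{-n}$. By continuity there is $u_r\in B(u_1,\rho-2T)$ with $\theta(u_r)=r$. Let $\cB_r=B(u_r,T^{1/2})$.

For $u\in\cB_r$ we have $\theta\leq1$ on $B(u,T)$, hence $|P_u|\leq2$ on $B(0,T)$. By Lemma~\ref{l=bernstein}, $P_u(s)\approx P_u(0)$ for $|s|\leq T^{1/2}$. Applying this at $u_r$ shows that $\theta\approx r$ on $\cB_r$. So for $u\in\cB_r$, the vector $v$ of Step 3 satisfies $|v|\approx|\pi'v|\approx r$.

It remains to replace $V'$ by $V$. For $s\in V$ of norm $T$, Lemma~\ref{l=sublinear} and the bound on $P_u$ give $|\pi's|\leq T^{1-c}$. So the angle between $V$ and $V'$ is negligible, and after a negligible change $D$ belongs to $H$. By Lemma~\ref{l=sublinear} again, replacing $\pi'$ by the projection with kernel $V$ has a negligible effect on $P_u$ in some long ball. Hence $v$ is almost inert for $\psi_u$, and $\dist(v,V)\approx r$.
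\end{proof}

\subsection{Many strands near one point}
Lemma~\ref{l=drift} realizes different distances $r$ at different places. We now realize many of them at the same place.

\begin{lemma}\label{l=many}
There are a chart $\varphi=\psi_{u}$ and a set $\Theta\subset\EE$ of at least $e^n$ vectors, of norm at most $2e^{-n}$ and $e^{-5n}$-separated modulo $V$, such that each $v\in\Theta$ is almost inert for $\varphi$ and satisfies
\[\psi_{u(v)}\approx(\varphi*v)D_v\qquad\text{for some }u(v)\in V,\ D_v\in H,\ |D_v|\leq e^{\eps n}.\]
Moreover, the elements $D_v$ are within $e^{-cn}$ of each other.
\end{lemma}

\begin{proof}
Partition the charts of size at most $e^n$ into at most $e^{C_2Qn}$ cells of diameter at most $e^{-Qn}$, where $C_2$ depends only on $A$. For a ball $\cB\subset V$, let $\mathcal N(\cB)$ be the number of cells that meet $\{\psi_u:u\in\cB\}$. Let $J$ be an integer larger than $C_2Q$.

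Start with the ball of radius $\exp(b^{-J}Qn)$ centered at $0$. Whenever the current ball $\cB$, of radius $R$, contains a ball $\cB'$ of radius $R^b$ with $\mathcal N(\cB')<e^{-n}\mathcal N(\cB)$, replace $\cB$ by $\cB'$. This stops in fewer than $J$ steps. We obtain a ball $\cB$ of radius $R\geq e^{Qn}$ in which every ball of radius $R^b$ meets at least a proportion $e^{-n}$ of the cells met by $\cB$.

Apply Lemma~\ref{l=drift} to $e^{3n}$ values of $r$ that are $e^{-4n}$-separated. Some cell is met by at least $e^{2n}$ of the balls $\cB_r$. Let $\varphi=\psi_u$ be a chart in this cell. Since the diameter of the cell is negligible, the conclusions of Lemma~\ref{l=drift} hold at $\varphi$ for each of these values of $r$. Finally, the elements of $H$ of size at most $e^{\eps n}$ can be covered by fewer than $e^n$ sets of diameter $e^{-cn}$, and one of these sets contains $D_v$ for at least $e^n$ vectors $v$.
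\end{proof}

Let $\Pi_v=\varphi(v+V)$ for $v\in\Theta$. These planes are almost inert with respect to $\varphi(V)$, and we need them to be so with respect to each other.

If $w\in v+V$ and $|w|\leq e^{\eps n}$, then moving along $V$ in Lemma~\ref{l=many} gives $u(w)\in V$ with
\begin{equation}\label{e=strand}
\psi_{u(w)}\approx\varphi_w,\qquad\text{where }\varphi_w:=(\varphi*w)D_v.
\end{equation}

\begin{lemma}\label{l=transitive}
Let $w,w'\in\Theta+V$ have norm at most $e^{\eps n}$. Then $\xi=\varphi_w^{-1}(\varphi(w'))$ is almost inert for $\psi_{u(w)}$.
\end{lemma}

\begin{proof}
Let $S=e^{cQn}$ with $c$ small, and let $s\in V$ with $|s|\leq S/2$. By Lemma~\ref{l=sublinear}, the continuous map sending $t\in V$ to the $V$-component of $w-g_t^\varphi(w)$ is within $S^{1-c}$ of the identity on $B(0,S)$. By Brouwer's theorem, it takes the value $s$ at some $t$. Since $w$ is almost inert, $g_t^\varphi(w+s)\approx w$, which means that $\varphi*(w+s)\approx\varphi*t*w$.

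In the last chart, the point $(\varphi*t)(w')$ has coordinates of norm at most $e^{\eps n}$. This point is negligibly close to $\varphi(w'+V)$, since $w'$ is almost inert. So the plane $\varphi(w'+V)$ stays within $e^{\eps n}$ of the origin in all the charts $\varphi*(w+s)$. By~\eqref{e=strand}, it follows that
\[\dist\big(g_s^{\psi_{u(w)}}(\xi),V\big)\leq e^{\eps n}\]
for $s$ in a long ball. By Lemma~\ref{l=bernstein}, the class of $g_s^{\psi_{u(w)}}(\xi)$ modulo $V$ is constant, up to a negligible error, on a smaller long ball.
\end{proof}

\subsection{Proof of Proposition~\ref{p=companions}}
The balls below are closed balls in weak leaves. Let $z_0$ be the center of $\varphi$ and let $\Theta_0=\Theta$. All the planes $\Pi_v$ meet $B(z_0,1)$. Given $z_k$ and $\Theta_k$, choose $z_{k+1}\in A(B(z_k,1))$ so as to maximize the cardinality of
\[\Theta_{k+1}=\{v\in\Theta_k:A^{k+1}\Pi_v\text{ meets }B(z_{k+1},1)\}.\]
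Since $A(B(z_k,1))$ is covered by boundedly many unit balls centered in it, $\#\Theta_{k+1}\geq c\,\#\Theta_k$.

The points $A^{-k}z_k$ stay at bounded distance from $z_0$, and in that region the planes $\Pi_v$ are $e^{-Cn}$-separated. So for a suitable $C_1$, the set $\Theta_{C_1n}$ consists of a single vector $v_0$. It follows that
\[K=\{0\leq k<C_1n:\Theta_{k+1}\neq\Theta_k\}\]
has at least $cn$ elements. Choose $y_0\in\Pi_{v_0}$ with $A^{C_1n}y_0\in B(z_{C_1n},1)$. Then $|A^ky_0-z_k|\lesssim1$ for $0\leq k\leq C_1n$. Write $y_0=\varphi(w_0)$, where $|w_0|\leq e^{\eps n}$, and put $u_0=u(w_0)$.

Let $k\in K$ and $z\in A^k\Pi_{v_0}\cap B(z_k,1)$. By the maximality in the choice of $z_{k+1}$, there is $v'\in\Theta_k$ such that $A^{k+1}\Pi_{v'}$ misses $B(Az,1)$. Thus $A^k\Pi_{v'}$ is at distance $\gtrsim1$ from $z$, but it contains a point $A^k\varphi(w')$ of $B(z_k,1)$. Here again $|w'|\leq e^{\eps n}$. Put
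\[\xi=\varphi_{w_0}^{-1}(\varphi(w')),\qquad v=D_k^{-1}\xi,\qquad u=u(w').\]

The chart $A^k\varphi_{w_0}D_k\approx\bar\psi_k$ has bounded size and is centered at $A^ky_0$. It sends $v$ to $A^k\varphi(w')$, and it sends $V$ and $v+V$ to $A^k\Pi_{v_0}$ and $A^k\Pi_{v'}$. Hence $|v|\lesssim1$ and $\dist(v,V)\gtrsim1$, which defines the compact set $B$.

By Lemma~\ref{l=transitive}, $\xi$ is almost inert for $\psi_{u_0}$. Since $|D_k|\leq e^{Cn}$, this gives (2). Finally $\varphi_{w'}=(\varphi_{w_0}*\xi)\Delta$, where $\Delta=D_{v_0}^{-1}D_{v'}$ is within $e^{-cn}$ of the identity. By~\eqref{e=strand},
\[A^k\psi_uD_k\approx(\bar\psi_k*v)\,D_k^{-1}\Delta D_k.\]
Dilations commute with $\Delta$, and $|\delta^kD_k|\leq e^{\eps n}$ by~\eqref{e=normalize}. So $D_k^{-1}\Delta D_k$ is still within $e^{-cn}$ of the identity, which gives (1).\qed

\section{Ladders and progressions: proof of Theorem~\ref{t=line}}\label{s=proof}

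\subsection{Ladders}
The group $H$ acts on $\EE/V$, which we identify with $V^\perp$. For $v\in\EE/V$ let $\|v\|=\max_i|v_i|^{1/\chi_i}$. Then $\|\delta^tv\|=e^t\|v\|$ and $\|Dv\|\lesssim|D|^C\|v\|$. So by~\eqref{e=normalize}, any normalizing sequence satisfies
\begin{equation}\label{e=speed}
e^{(k'-k)/2}\lesssim\frac{\|D_{k'}^{-1}v\|}{\|D_k^{-1}v\|}\lesssim e^{2(k'-k)}\qquad\text{for }k\leq k',\ v\neq0.
\end{equation}
Let $q=\dim\cR$. For a $q$-tuple $Z$ of vectors of $\EE/V$, let $\|Z\|$ be the largest value of $\|v\|$ on $Z$.

\begin{definition}
Let $\Gamma\geq1$. A \emph{$\Gamma$-ladder} is a sequence $Z=(Z_m)_{m\in\ZZ}$ of $q$-tuples such that for \emph{every} $D\in H$, and all $m<m'$ in the \emph{support} $\{m:Z_m\neq0\}$,
\begin{equation}\label{e=ladder}
\tfrac12(m'-m)-\Gamma\leq\log\frac{\|DZ_m\|}{\|DZ_{m'}\|}\leq2(m'-m)+\Gamma.
\end{equation}
It is \emph{centered} if $\big|\log\|Z_m\|\big|\leq2|m|+8\Gamma$ on its support.
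\end{definition}

The group $H$ and the shift of indices act on $\Gamma$-ladders. The centered $\Gamma$-ladders form a compact space for the product topology. On this space the support, seen as a point of $\{0,1\}^\ZZ$, varies continuously.

\begin{lemma}\label{l=center}
Let $Z$ be a $\Gamma$-ladder whose support is unbounded in both directions, and let $(D_k)$ be a normalizing sequence. There are integers $m(k)$ such that $(D_k^{-1}Z_{m(k)+m})_{m}$ is centered and
\[\tfrac14(k'-k)-\Gamma'\leq m(k')-m(k)\leq4(k'-k)+\Gamma'\qquad\text{for }k\leq k',\]
where $\Gamma'$ depends only on $\Gamma$ and $f$.
\end{lemma}

\begin{proof}
Define $\lambda_k(m)=-\log\|D_k^{-1}Z_m\|$ on the support, and interpolate linearly in the gaps. The increments of $\lambda_k$ between any two integers obey the bounds of~\eqref{e=ladder}, with $3\Gamma$ in place of $\Gamma$. Let $m(k)$ be the least integer at which $\lambda_k\geq0$. Then $0\leq\lambda_k(m(k))\leq2+3\Gamma$, so the shifted ladder is centered. The last claim follows from~\eqref{e=speed}.
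\end{proof}

\subsection{States}
A \emph{type} is a pair $(\Gamma,\nu)$, where $\nu$ is an ergodic shift-invariant probability measure on $\{0,1\}^\ZZ$ other than the Dirac mass at the zero sequence. A sequence is \emph{generic} for $\nu$ if its forward and backward empirical measures both converge to $\nu$.

\begin{definition}
Let $(\Gamma_i,\nu_i)_{i<\kappa}$ be a family of types indexed by a countable ordinal. A \emph{state} $\omega=(\psi,(Z^i)_{i<\kappa})$ consists of a normalized chart $\psi\in\cC_0$ and centered $\Gamma_i$-ladders $Z^i$ with the following property: whenever $i_1>\dots>i_r$ and each $v_s$ is a vector of $Z^{i_s}$, the sequence $(v_1,\dots,v_r)$ is admissible for $\psi$.

The state is \emph{generic} if the support of each $Z^i$ is generic for $\nu_i$. The family is \emph{realizable} if it has a generic state.
\end{definition}

By Lemma~\ref{l=admissible}, the states of a given family form a compact metrizable space.

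Let $\omega$ be a generic state, let $u\in V$, and let $(D_k)$ be a normalizing sequence for $\psi*u$. By Lemmas~\ref{l=admissible} and~\ref{l=center}, the chart $A^k(\psi*u)D_k$ and the ladders $D_k^{-1}Z^i$, shifted by $m_i(k)$, form a state $\omega_k$. We call $(\omega_k)$ the \emph{orbit of $\omega$ through $u$}.

The next lemma says that the distortion of the frames does not affect the statistics of the ladders.

\begin{lemma}\label{l=generic}
Let $\omega$ be a generic state. For infinitely many integers $M$, let $(\omega^M_k)$ be the orbit of $\omega$ through a point $u_M$ with $|\psi*u_M|\leq e^M$. Under any weak limit of the measures $\frac1M\sum_{k=0}^{M-1}\delta_{\omega^M_k}$, the law of the support of the $i$-th ladder is at most $\Gamma_i''\nu_i$, where $\Gamma_i''$ depends only on $\Gamma_i$ and $f$. In particular, almost every state is generic.
\end{lemma}

\begin{proof}
We have $|D_0|\lesssim e^M$, so $|m_i(k)|\leq CM$ for $0\leq k<M$ when $M$ is large. By Lemma~\ref{l=center}, the map $k\mapsto m_i(k)$ has multiplicity bounded in terms of $\Gamma_i$ and $f$. So the law of the support is at most a constant times the empirical measure, over $[-CM,CM]$, of the support of $Z^i$. This measure converges to $\nu_i$.
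\end{proof}

\subsection{An inductive property}

\begin{proposition}\label{p=limit}
Let $\kappa$ be a countable limit ordinal. A family of types indexed by $\kappa$ is realizable if all its proper initial segments are.
\end{proposition}

\begin{proof}
Take ordinals $\kappa_r$ increasing to $\kappa$, and a generic state for each $\kappa_r$. Lemma~\ref{l=generic} with $u_M=0$ gives a measure on the states indexed by $\kappa_r$. Adding zero ladders, we regard it as a measure on the states indexed by $\kappa$. The constants $\Gamma''_i$ do not depend on $r$. So under a weak limit of these measures, the law of the $i$-th support is at most $\Gamma_i''\nu_i$ for every $i<\kappa$, and almost every state is generic.
\end{proof}

\begin{proposition}\label{p=successor}
Any realizable family indexed by $\kappa$ extends to a realizable family indexed by $\kappa+1$.
\end{proposition}

\begin{proof}
For a state $\omega=(\psi,(Z^i))$, let $\cV(\omega)$ be the set of $v\in\EE/V$ such that $(v,v_1,\dots,v_r)$ is admissible for $\psi$ whenever $r\geq0$, $i_1>\dots>i_r$ and each $v_s$ is a vector of $Z^{i_s}$. The relation $v\in\cV(\omega)$ is closed. We need a generic state $\omega$ and a suitable ladder made of vectors of $\cV(\omega)$.
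\medskip

\noindent{\bf Step 1:} \emph{a stationary process of states.}
Take a generic state, with chart $\psi$, and apply Proposition~\ref{p=companions}. Let $(\omega_k)$ be its orbit through $u_0$, and let $\Delta_k=D_k^{-1}D_{k+1}$, which lies in a fixed compact subset of $H$. Average the shifts of the sequence $(\omega_k,\Delta_k)$ over $0\leq k<C_1n$, and take a weak limit as $n\to\infty$. This gives a stationary process, which we still write $(\omega_k,\Delta_k)_{k\in\ZZ}$.

In the limit, $\omega_{k+1}$ is still obtained from $\omega_k$ by applying $A$ and $\Delta_k$ and shifting each ladder by a bounded amount. Hence $\cV(\omega_{k+1})=\Delta_k^{-1}\cV(\omega_k)$. Also, the products of the $\Delta_k$ still satisfy the second bound in~\eqref{e=normalize}. By Lemma~\ref{l=generic}, $\omega_0$ is almost surely generic.
\medskip

\noindent{\bf Step 2:} \emph{$\cV(\omega_0)\neq\{0\}$ with positive probability.}
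Let $\mathcal Z$ be the closed set of states $\omega$ such that $\cV(\omega)$ meets the image of $B$ in $\EE/V$. Return to the orbit at stage $n$, and let $k\in K$, $u$ and $v$ be as in Proposition~\ref{p=companions}. By Lemma~\ref{l=admissible}, the sequences drawn from the ladders of $\omega_k$ are admissible for $A^k\psi_uD_k$ as well as for $\bar\psi_k$.

Consider a limit of such pairs $(\omega_k,v)$ as $n\to\infty$, and let $\bar\psi$ be the limit chart. By item (2) of the proposition, the limit vector $v$ is inert for $\bar\psi$. By item (1), the sequences drawn from the limit ladders are admissible for $\bar\psi*v$. So the limit state belongs to $\mathcal Z$. Since $\#K\gtrsim n$, the set $\mathcal Z$ has positive probability.
\medskip

\noindent{\bf Step 3:} \emph{the new ladder.}
For each weight $a\in(0,\chi_j]$, let $\ev_a(v)$ be the vector formed by the monomials of weight $a$ in the coordinates of $v\in\EE/V$. Then $\|v\|\asymp\max_a|\ev_a(v)|^{1/a}$, and $\ev_a(Dv)=D^{(a)}\ev_a(v)$ for a linear representation $D\mapsto D^{(a)}$ of $H$. Let $Y_a(\omega)$ be the linear span of $\ev_a(\cV(\omega))$.

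Call $\omega$ \emph{$t$-good} if there is a nonzero $q$-tuple $Z(\omega)$ in $\cV(\omega)$ such that, for each $a$, the symmetric convex hull of $\ev_a(Z(\omega))$ lies between the balls of radii $1/t$ and $t$ of $Y_a(\omega)$. This is a Borel condition. In that case
\begin{equation}\label{e=span}
\|DZ(\omega)\|\asymp\max_a\big\|D^{(a)}|_{Y_a(\omega)}\big\|^{1/a}\qquad\text{for every }D\in H,
\end{equation}
with constants depending on $t$ but not on $D$.

Every state with $\cV(\omega)\neq\{0\}$ is $t$-good for some $t$. By Step 2, we can fix $t$ such that $\omega_0$ is $t$-good with positive probability. By the ergodic decomposition, there is then a realization of the process for which $\omega_0$ is generic and the set $\{m:\omega_m\text{ is $t$-good}\}$ is generic for an ergodic measure $\nu_\kappa$ other than the Dirac mass at zero.

For this realization define $D_0=\mathrm{Id}$ and $D_{m+1}=D_m\Delta_m$. Let $Z_m=D_mZ(\omega_m)$ if $\omega_m$ is $t$-good, and $Z_m=0$ otherwise. All these vectors lie in $\cV(\omega_0)$. For $m<m'$, the element $D_m^{-1}D_{m'}$ maps $Y_a(\omega_{m'})$ onto $Y_a(\omega_m)$, and it differs from $\delta^{m-m'}$ by an element of size $\lesssim e^{\eps(m'-m)}$. Applying~\eqref{e=span} to $DD_m$ and to $DD_{m'}$, we obtain~\eqref{e=ladder} for some constant $\Gamma_\kappa$ and all $D\in H$. By Lemma~\ref{l=center}, a shift of $(Z_m)$ is centered. Adding it to $\omega_0$ with the index $\kappa$ gives the required generic state.
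\end{proof}

\subsection{Conclusion of the proof}
The empty family is realized by any normalized chart of $\cC_0$. By Propositions~\ref{p=limit} and~\ref{p=successor} and transfinite recursion, there is a family of types $(\Gamma_i,\nu_i)$, indexed by all the countable ordinals, whose countable initial segments are all realizable.

Since the family is uncountable, there is $\Gamma$ such that infinitely many indices $i$ satisfy $\Gamma_i\leq\Gamma$ and give the symbol $1$ a $\nu_i$-probability at least $1/\Gamma$. Let $I$ be a countably infinite set of such indices. It lies in a countable initial segment. Take a generic state $(\psi,(Z^i))$ for this segment, and a normalizing sequence $(D_k)$ for $\psi$.

By~\eqref{e=speed}, there is a compact set $B'\subset(\EE/V)\setminus\{0\}$ with the following property: for each $i$ and each $m$ in the support of $Z^i$, there is an integer $k$ such that the largest vector of $D_k^{-1}Z^i_m$ lies in $B'$. For $i\in I$ and large $m$, \eqref{e=speed} and~\eqref{e=ladder} show that $0\leq k\leq5m$, and that the number of values of $m$ sharing the same $k$ is bounded in terms of $\Gamma$ and $f$. Hence there is $\beta>0$ such that, for every $i\in I$, the set
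\[\{k\geq0:D_k^{-1}Z^i\text{ has a vector in }B'\}\]
has lower density at least $\beta$.

Since $I$ is infinite, there are integers $k$ that belong to as many of these sets as we wish. Given $r$, the compactness of $B'$ then provides $k$, indices $i_1>\dots>i_r$, and vectors $v_s\in B'$ of $D_k^{-1}Z^{i_s}$ that are within $1/r$ of each other. The sequence $(v_1,\dots,v_r)$ is admissible for the normalized chart $A^k\psi D_k$.

Let $r\to\infty$ along a subsequence. By Lemma~\ref{l=admissible}, we obtain a chart and a vector $v\in B'$ for which the constant sequences $(v,\dots,v)$ of all lengths are admissible. This contradicts Lemma~\ref{l=progression}, and Theorem~\ref{t=line} is proved.\qed

\end{document}
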